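\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
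\newcommand{\bbZ}{\mathbb{Z}}

\begin{document}

\title[Bogomolov-Gieseker inequality for complete intersections]{A generalized Bogomolov-Gieseker inequality for complete intersection schemes in products of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a generalized Bogomolov-Gieseker inequality in all dimensions for every complete intersection in a product of projective spaces. The singularities and the characteristic are arbitrary, and so are the polarization and the twist taken from the ambient space. For smooth threefolds this is the inequality conjectured by Bayer, Macr\`i and Toda. The main step is that the corresponding family of Bridgeland stability conditions is inherited by divisors.
\end{abstract}

\maketitle

\section{Introduction}

On a surface, the existence of Bridgeland stability conditions \cite{Bri07, Bri08} rests on the Bogomolov inequality. Bayer, Macr\`i and Toda \cite{BMT14} proposed a replacement for threefolds. It says that a tilt-stable object $E$ of slope $\nu_{\omega,B}(E)=0$ satisfies
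\begin{equation}\label{eq:bmt}
\ch_3^B(E)\leq\frac{\omega^2}{6}\ch_1^B(E).
\end{equation}
Macr\`i proved this for $\bbP^3$ in \cite{Mac14}, and Schmidt for the smooth quadric in \cite{Sch14}. Abelian threefolds \cite{MP15, BMS16} and Fano threefolds of Picard rank one \cite{Li19a} followed. Weaker forms were obtained for the quintic \cite{Li19b} and other Calabi-Yau threefolds \cite{FKLR25}, and Liu and Mao \cite{LM26} extended the theory to singular schemes. Some hypothesis is needed, because \eqref{eq:bmt} fails on the blow-up of $\bbP^3$ at a point \cite{Sch17}. For arbitrary smooth varieties in characteristic zero, Li, Liu, Perry and Zhao \cite{LLPZ26} prove it with an error term. The preprint \cite{OAI26} gives a strong inequality on complex threefolds above a volume threshold.

A version for all dimensions is due to Li \cite[Conjecture 1.1]{Li25}. It predicts a family of stability conditions with prescribed central charges at all volumes. Stability conditions are now known to exist on all projective schemes \cite{Li26, LLL26}. Those are restricted from projective space, which requires large volume and introduces a Todd class into the central charge. We remove both restrictions for complete intersections.

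Let $X$ be a complete intersection of dimension $n\geq1$ in $P=\bbP^{N_1}\times\dots\times\bbP^{N_r}$ over an algebraically closed field. It may be singular, reducible or nonreduced (see Section \ref{sec:ci}). Fix $\bbR$-divisors $\omega$ and $B$ on $P$ with $\omega$ ample. For a complex polynomial $h=\sum_{e=0}^n c_ex^e$ put
\begin{equation}\label{eq:Zh}
Z_h:=-\sum_{e=0}^n c_e\frac{e!}{n!}\,\omega^{n-e}\ch_e^B.
\end{equation}
For instance, $Z_{(x-i)^n}=-\int e^{-B-i\omega}\ch$.

\begin{thm}(See Theorem \ref{thm:main})
For every monic $f$ of degree $n$ with all roots in the upper half plane, $Z_f$ is the central charge of a stability condition on $D^b(X)$. Its semistable objects satisfy
$$|Z_h(E)|\leq|Z_f(E)|\quad\text{whenever $|h|\leq|f|$ on $\bbR$}.$$
If $X$ is a smooth threefold and $\omega$ is a multiple of an integral class, then \eqref{eq:bmt} holds.
\end{thm}

For smooth $X$ and $B=0$, the first statement is Li's conjecture, rewritten with the Hermite-Biehler theorem. The inequality is a form of the bound in \cite[Theorem 1.3(5)]{Li25}. In positive characteristic the proof also yields the Bogomolov inequality for the $H$-discriminant on these surfaces and threefolds. For hypersurfaces in projective space that is due to Koseki \cite{Kos23}. We say nothing about classes $\omega$ and $B$ that do not come from $P$.

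The theorem follows by induction from Proposition \ref{prop:divisor}, which passes from a scheme $Y$ to a divisor $X$ and is not specific to $P$. We degenerate the equation of $X$ to zero. The graded category of the degenerate divisor is the tensor product of $D^b(Y)$ with a category of type $A_\infty$. On the second factor we obtain stability conditions from flat polygons as in \cite{HKK17}. The polygons are images of harmonic maps of the kind studied by Sheil-Small \cite{She89}. We then form product stability conditions (compare \cite{Liu21, HKS21}) and merge the parameters of the two factors. This imitates the Grace-Walsh-Szeg\H{o} theorem \cite{RS02} and Asano's contraction \cite{Asa70} for polynomials. Langton's method \cite{Lan75} brings us back to $X$. The comparison with tilt-stability by restriction to a surface follows an idea of Cheng and Feyzbakhsh \cite{CF26}.

Section \ref{sec:construction} collects general facts on stability, and Section \ref{sec:poly} treats families with polynomial central charge. Section \ref{sec:ci} sets up the geometry. The theorem is proved in Section \ref{sec:main}.

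\subsection*{Notation}
We work over an algebraically closed field $\Bbbk$. All functors are derived, and $\ch^B=e^{-B}\ch$. The open upper half plane is $\bbH$. The set of monic polynomials of degree $k$ with all roots in $\bbH$ is $\cU_k$.

\section{Construction of Stability Conditions}
\label{sec:construction}

We first recall tilt-stability on a smooth threefold. Let $\mu_{\omega,B}=\omega^2\ch_1^B/\omega^3\ch_0$. The heart $\cB^{\omega,B}$ is generated by the sheaves whose quotients all have $\mu_{\omega,B}>0$, together with the shifts $F[1]$ of the sheaves whose subsheaves all have $\mu_{\omega,B}\leq0$. Put
$$\nu_{\omega,B}:=\frac{\omega\ch_2^B-\frac{\omega^3}{2}\ch_0}{\omega^2\ch_1^B}.$$
A slope with vanishing denominator is $+\infty$. An object $E\in\cB^{\omega,B}$ is \emph{$\nu_{\omega,B}$-stable} if $\nu_{\omega,B}(F)<\nu_{\omega,B}(E/F)$ for all nonzero proper subobjects $F$.

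A stability condition $\sigma=(Z,\cP)$ is always taken with respect to a map $v$ from the Grothendieck group to a lattice $\Lambda$. It satisfies the support property: $\|v(E)\|\leq C|Z(E)|$ for semistable $E$. We call $C$ a \emph{support constant}, and we scale the norm so that nonzero elements of $\Lambda$ have norm at least $1$. We write $\phi^\pm(E)$ for the extremal phases, $m(E)$ for the mass, and $d$ for the distance between slicings. Below any bound the mass takes only finitely many values. The \emph{stable factors} of an object are the Jordan-H\"older factors of its Harder-Narasimhan (HN) factors. A \emph{family} is a continuous map to $\Stab_\Lambda$. We use the following facts.

\begin{enumerate}
\item[(F1)] \cite[Sections 6--8]{Bri07} The space $\Stab_\Lambda$ is Hausdorff and $\sigma\mapsto Z$ is a local homeomorphism. So two families over a connected base with the same central charges agree once they agree at one point. A ball around $Z$, whose radius depends only on a support constant, lifts to $\Stab_\Lambda$. The functions $\phi^\pm(E)$ and $\log m(E)$ are continuous, uniformly in $E$. Stability of an object is open and semistability is closed. The group $\bbC$ acts, so central charges can be rescaled.
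\item[(F2)] \cite[Proposition A.5]{BMS16} Let $Q$ be a quadratic form that is nonnegative on $\sigma$-semistable objects. A path of central charges starting at $Z$, on whose kernels $Q$ is negative definite, lifts to $\Stab_\Lambda$. Along the lift, $Q$ stays nonnegative on semistable objects.
\end{enumerate}

The first lemma is a known variant of \cite[Lemma 6.4]{Bri07}, see \cite{FLZ22}.

\begin{lem}\label{lem:unique}
If $(Z,\cP)$ and $(Z,\cP')$ are stability conditions with $d(\cP,\cP')\leq1$, then $\cP=\cP'$.
\end{lem}
\begin{proof}
Let $E\in\cP'(\phi)$, and suppose that its first HN factor $G$ for $\cP$ has phase $\psi>\phi$. Then $G$ is an extension of $E$ by an object of $\cP(<\psi-1)\subset\cP'(<\psi)$. Hence $G\in\cP'[\psi-1,\psi)$, and $Z(G)$ cannot have phase $\psi$. The last HN factor is treated dually.
\end{proof}

\begin{lem}\label{lem:analytic}
Let $\sigma_s$ be a family over a bounded interval $I$, with central charge real analytic near $\bar I$. Assume that the classes of the stable factors of $E$, for all $s\in I$, form a finite set. Then finitely many points cut $I$ into intervals, on each of which one fixed filtration of $E$ has stable factors of nonincreasing phase.
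\end{lem}
\begin{proof}
For classes $v,v'$ in the finite set, the function $\Im(Z_s(v)\overline{Z_s(v')})$ vanishes identically or has finitely many zeros. Remove these zeros, and take the filtration by stable factors at a point of a remaining interval. As $s$ moves, the order of the phases is kept. If a factor first became strictly semistable at $s_1$, its Jordan-H\"older factors would have classes in the finite set. They would be stable of equal phase near $s_1$. So the factor would have been strictly semistable earlier.
\end{proof}

The finiteness assumption is automatic if $I$ is compact. Following the factors, we get three consequences for analytic paths.
\begin{itemize}
\item If $|\dot Z/Z|\leq c$ on semistable objects, then $\phi^\pm(E)$ and $\log m(E)$ are $c$-Lipschitz for all $E$.
\item If $\Im(\dot Z/Z)\geq0$ on semistable objects, then $\phi^\pm(E)$ are nondecreasing.
\item If $\Im Z$ changes only by positive scalars, then $\cP(0,1]$ is constant.
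\end{itemize}

\begin{lem}\label{lem:mass}
Let $B\to C\to A$ be a nonsplit triangle with $A\in\cP(\phi)$ and $B\in\cP(<\phi)$. Then $m(C)<m(A)+m(B)$.
\end{lem}
\begin{proof}
Rotate so that $\phi=0$, and use the heart $\cP[0,1)$. The map $A\to B[1]$ factors through a nonzero map to $B_0=H^0(B[1])$. Let $I$ be its image and $Q$ its cokernel. The kernel and $I$ lie in $\cP(0)$, so
$$m(A)+m(B)-m(C)=m(I)+m(B_0)-m(Q).$$
The HN polygon of $Q$, translated by $Z(I)>0$, lies in that of $B_0$. Thus $m(Q)$ is the length of a convex path from $Z(I)$ to $Z(B_0)$. This path is enclosed by the convex path that goes from $Z(I)$ to $0$ and then along the HN polygon of $B_0$. The latter has length $m(I)+m(B_0)$. The two paths differ, since $Q$ has no factor of phase $1$.
\end{proof}

\begin{lem}\label{lem:sector}
Let $(Z,\cG)$ be a stability condition and $W\in\Hom(\Lambda,\bbC)$. Assume that the ratios $W(E)/Z(E)$ for semistable $E$ lie in a compact subset $K$ of
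$$\Sigma=\{re^{i\pi\phi}:r>0,\ \alpha\leq\phi\leq\beta\},\qquad\beta<\alpha+1.$$
Then there is a stability condition $(W,\cP)$ with $\cG(\phi)\subset\cP[\phi+\alpha,\phi+\beta]$ for all $\phi$.
\end{lem}
\begin{proof}
Put $Z_{t,\vartheta}=(1-t)e^{i\pi\vartheta}Z+tW$ for $t\in[0,1]$ and $\vartheta\in[\alpha,\beta]$. Take an open half plane containing $\Sigma$ with $0$ on its boundary. In it choose a disc $\{|\lambda-c|<R\}$ containing $K$. For small $\varepsilon>0$ the form $R^2|Z|^2-|W-cZ|^2-\varepsilon\|v\|^2$ satisfies (F2) for all $Z_{t,\vartheta}$. So these central charges lift, starting from the rotations of $(Z,\cG)$, and $W/Z$ stays in the half plane on semistable objects. Varying the half plane, we see that it stays in $\Sigma$. Hence phases increase with $t$ for $\vartheta=\alpha$ and decrease for $\vartheta=\beta$. The endpoint $t=1$ does not depend on $\vartheta$, by (F1).
\end{proof}

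\section{Polynomial Families}
\label{sec:poly}

A \emph{polynomial family of degree $k\geq1$} is a family $\sigma_z$, $z\in\bbH$, whose central charge $Z_z$ is a polynomial in $z$ of degree at most $k$. It determines homomorphisms $Z_h$, linear in $h\in\bbC[x]_{\leq k}$, by the rule $Z_{(x-z)^k}=Z_z$. We study these with a maximum principle.

\begin{lem}\label{lem:max}
Let $\sigma_t$ be a family over a compact metric space and $\psi(t)\geq0$ a continuous function. Let $N$ be a seminorm on $\Lambda_\bbR$ and $0<\rho<1$. On pairs $(E,t)$ with $E$ semistable for $\sigma_t$ consider
$$J(E,t)=\psi(t)N(E)^\rho/|Z_t(E)|.$$
If $J\not\equiv0$, then $J$ attains its maximum, and $E$ is $\sigma_t$-stable at every maximum $(E,t)$.
\end{lem}
\begin{proof}
The function $N^\rho$ is subadditive. So any $E\neq0$ has a stable factor $E'$ with $N(E')^\rho/m(E')\geq N(E)^\rho/m(E)$. The inequality can be made strict if $N(E)>0$ and $E$ is not stable. This gives the last claim.

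Take a maximizing sequence $(E_l,t_l)$ with $t_l\to t$. The ratio of the masses of $E_l$ at $t$ and at $t_l$ tends to $1$. Passing to stable factors, we may thus assume $t_l=t$. Since $J(E,t)\leq C\|v(E)\|^{\rho-1}$, only finitely many classes occur.
\end{proof}

\begin{prop}\label{prop:polar}
A polynomial family extends uniquely to a family $\sigma_f$, $f\in\cU_k$, with central charges $Z_f$. If $\sigma_z$ depends continuously on further parameters, so does $\sigma_f$.
\end{prop}

We call $\sigma_f$ the \emph{polarization} of $\sigma_z$.

\begin{proof}
For $p\in\bbH^k$ write $Z_p=Z_{\prod(x-p_a)}$. This is symmetric, and affine in each $p_a$. Let $\Delta\subset\bbH$ be a closed disc with center $c$, and suppose that the family has been extended over $\Delta^k$. We claim that a support constant for the diagonal is one for all of $\Delta^k$.

Apply Lemma \ref{lem:max} with $\psi=1$ and $N=\|\cdot\|$. Fix an object $E$ that occurs in a maximum, and put $Q(p)=Z_p(E)$. Let $M$ be the compact set of all $p$ such that $(E,p)$ is a maximum. As $E$ is stable near $M$, every $p\in M$ is a local minimum of $|Q|$ on $\Delta^k$. Moreover, $M$ contains every path in $\Delta^k$ starting at $p$ along which $Q$ is constant. If $p_a$ is interior to $\Delta$, then $Q$ is constant in this variable by the minimum principle. Hence $M$ meets $(\partial\Delta)^k$.

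Choose $p\in M$ and a closed arc $\Gamma\subset\partial\Delta$ containing all $p_a$, with $\Gamma$ as short as possible. Subject to this, let as few coordinates as possible be endpoints of $\Gamma$. Suppose that $\Gamma$ has distinct endpoints $p_1,p_2$. If $\partial_1Q$ or $\partial_2Q$ vanishes at $p$, we can move that coordinate into the interior of $\Gamma$.

Otherwise, the level set of $Q$ in these two variables is the graph of a M\"obius involution $\iota$ exchanging $p_1$ and $p_2$. By minimality, $(p_a-c)\partial_aQ/Q$ is real and negative for $a=1,2$. So $\iota(\partial\Delta)$ passes through $p_1$ and is tangent to $\partial\Delta$ at $p_2$, with the opposite orientation. Thus $\iota$ preserves $\partial\Delta$ and reverses its orientation, and we can move both coordinates into the interior of $\Gamma$.

Either case contradicts our choice. So $M$ meets the diagonal, and the claim follows by letting $\rho\to1$.

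Now let $\Delta$ run through the hyperbolic discs centered at $i$. By the claim and (F1), the set of radii for which the extension exists is open and closed. The extension is symmetric in $p$ by uniqueness. The support constants are locally uniform in further parameters, which gives the last statement.
\end{proof}

\begin{prop}\label{prop:measure}
If $E$ is $\sigma_f$-semistable, then there is a probability measure $\mu$ on $\bbR\cup\{\infty\}$ such that
$$Z_h(E)=Z_f(E)\int\frac hf\,d\mu\qquad\text{for all }h\in\bbC[x]_{\leq k}.$$
\end{prop}
\begin{proof}
By the Hahn-Banach and Riesz theorems it suffices to show $|Z_h(E)|\leq|Z_f(E)|$ when $|h|\leq|f|$ on $\bbR$. For $|s|<1$, the polynomial $f+sh$ has degree $k$ and no real root. So it is a multiple of an element of $\cU_k$, and $Z_f+sZ_h$ lifts to a family over the unit disc.

Fix $r<1$ and apply Lemma \ref{lem:max} on $|s|\leq r$, with $\psi=r-|s|$ and $N=|Z_h|$. We may assume $J\not\equiv0$. Let $(G,s)$ be a maximum and $s_0=-Z_f(G)/Z_h(G)$. Then $(r-|s|)/|s-s_0|$ has a local maximum at $s$. If $|s_0|<r$, this function increases strictly along the segment from $s$ to $s_0$. Hence $|s_0|\geq r$, and therefore $\psi(s)N(G)\leq|Z_{f+sh}(G)|$. It follows that $J\leq c^{\rho-1}$, where $c>0$ is a lower bound for all masses over the disc $|s|\leq r$. Evaluate at $(E,0)$, and let first $\rho\to1$ and then $r\to1$.
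\end{proof}

\begin{lem}\label{lem:deriv}
Let $\sigma_\zeta$, $\zeta\in\bbH^r$, be a family whose central charge is a polynomial of degree at most $D$. Put $y=\min_a\Im\zeta_a$. There is a constant $C=C(D,r)$ such that
$$|\partial^\gamma Z_\zeta(E)|\leq Cy^{-|\gamma|}|Z_\zeta(E)|$$
for all multi-indices $\gamma$ and all $\sigma_\zeta$-semistable $E$.
\end{lem}
\begin{proof}
For $\eta\in[0,1]^r$, apply Proposition \ref{prop:measure} to $z\mapsto\sigma_{\zeta+y(z-i)\eta}$, with $f=(x-i)^D$ and $h=(x-i)^e$. This bounds all powers of the derivative in direction $\eta$. These powers span the operators $\partial^\gamma$.
\end{proof}

\begin{lem}\label{lem:point}
Assume that $Z_z(E)$ does not depend on $z$. If $E$ is stable for one $\sigma_f$, then it is stable of the same phase for all of them.
\end{lem}
\begin{proof}
We show that the open set where $E$ is stable is closed. At a boundary point $f$, let $E_l$ be the Jordan-H\"older factors, with measures $\mu_l$. Let $p$ be a root of $f$. From $Z_{f/(x-p)}(E)=0$ we get $\sum_l m(E_l)\int(x-p)^{-1}d\mu_l=0$. The integrand has positive imaginary part on $\bbR$, so every $\mu_l$ is concentrated at $\infty$. Hence the central charges of the $E_l$ are constant on $\cU_k$. If there were several factors, $E$ would be strictly semistable near $f$.
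\end{proof}

\section{Complete Intersections}
\label{sec:ci}

By a \emph{complete intersection} in $P$ we mean the last member of a chain $P\supset X_1\supset\dots\supset X_c$. Each member is an effective Cartier divisor in the previous one, cut out by a multihomogeneous form. For forms of positive degree in every factor, this only says that $X_c$ has codimension $c$.

Let $Y$ be a projective local complete intersection scheme of pure dimension. For $E\in D^b(Y)$ put $\ch(E)=\operatorname{td}(Y)^{-1}\cap\tau_Y(E)$. Here $\tau_Y$ is the Riemann-Roch transformation and $\operatorname{td}(Y)$ is the Todd class of the virtual tangent bundle \cite[Chapter 18]{Ful98}. For smooth $Y$ this is the usual Chern character. If $i\colon X\to Y$ is an effective Cartier divisor of class $L$, then
\begin{equation}\label{eq:grr}
i_*\ch(E)=\frac{L}{1-e^{-L}}\ch(i_*E).
\end{equation}

Fix line bundles $H_1,\dots,H_r$ on $Y$. We identify $\zeta\in\bbC^r$ with $\sum\zeta_aH_a$ and put $Z_\zeta=-\int e^{-\zeta}\ch$. Let $v(E)$ be the polynomial $\zeta\mapsto Z_\zeta(E)$. Its coefficients are rational with bounded denominators, so these polynomials form a lattice $\Lambda$.

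\begin{defi}
A \emph{standard family} on $Y$ is a family $\sigma_\zeta\in\Stab_\Lambda(D^b(Y))$, $\zeta\in\bbH^r$, with central charges $Z_\zeta$, such that $\sigma_{\zeta+H_a}=\sigma_\zeta\otimes H_a$ and all skyscraper sheaves are stable of phase $1$.
\end{defi}

A nonzero coefficient of top degree of $v(E)$ is, up to a factorial, a partial derivative at any point. So Lemma \ref{lem:deriv} gives, for every $y>0$, a constant $c>0$ such that in a standard family
\begin{equation}\label{eq:gap}
m_{\sigma_\zeta}(E)\geq c\quad\text{whenever $E\neq0$ and all $\Im\zeta_a\geq y$.}
\end{equation}

To start the induction we adapt Li's construction for $\bbP^N$. Let $C$ be an elliptic curve, and equip $C^N$ with the pullbacks $h_1,\dots,h_N$ of the origin. We use three results. They are in \cite[Sections 3--6]{Li26} over $\bbC$, and in \cite[Sections 3--5 and Appendix B]{LLL26} over any field. They build on \cite{Liu21, FLZ22, Pol07}.
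\begin{enumerate}
\item[(a)] There is an element of $\Stab_\Lambda(D^b(C^N))$ with central charge $Z_{(i,\dots,i)}$. For every element of this space the skyscraper sheaves are stable of the same phase. This phase and the central charge determine the element.
\item[(b)] Let $\pi$ be a finite surjective map of smooth projective varieties. A stability condition on the source with $\pi^*\pi_*\cP(\phi)\subset\cP(\leq\phi)$ induces one on the target, in which $E$ is semistable if and only if $\pi^*E$ is. One on the target with $\pi_*\pi^*\cP(\phi)\subset\cP(\geq\phi)$ induces one on the source in the same way, using $\pi_*$.
\item[(c)] Let $g\colon C^N\to(\bbP^1)^N\to\bbP^N$ be the quotient by $W=\{\pm1\}^N\rtimes S_N$. The kernel of $g^*g_*$ is an iterated extension of the kernels of functors $F\mapsto w^*F\otimes M^{-1}$. Here $w\in W$, and $M$ is numerically a nonnegative combination of the $h_j$.
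\end{enumerate}

\begin{prop}\label{prop:base}
The product $P$ has a standard family with respect to the hyperplane classes of its factors.
\end{prop}
\begin{proof}
Put $N=\sum N_a$. Let $\Omega\subset\bbH^N$ be the set of $\zeta$ for which $Z_\zeta$ is the central charge of a stability condition $\sigma_\zeta$ on $C^N$ with points of phase $1$. By (a), $\Omega$ is open and nonempty, and $\sigma_\zeta$ is unique and continuous. In particular it is fixed by translations and by $\operatorname{Pic}^0$. So both halves of (b) apply to multiplication on one factor by an integer $l$ that is invertible in $\Bbbk$. Thus $\Omega$ is invariant under $\zeta_j\mapsto l^{\pm2}\zeta_j$, and also under $\zeta_j\mapsto\zeta_j\pm1$. The group generated by these maps has only dense orbits, so $\Omega=\bbH^N$.

Proposition \ref{prop:measure} in the variable $\zeta_j$ gives $\Im(\partial_jZ/Z)\leq0$ on semistable objects. Hence tensoring with $M^{-1}$ as in (c) does not increase $\phi^+$. Let $g\colon C^N\to P$ be the product of the quotient maps, and let $\zeta$ be constant on each block of coordinates. Then $\sigma_\zeta$ is fixed by the product of the groups $W$. By (c) and (b) it descends to $P$. Since $g^*$ preserves HN filtrations, the result is continuous in $\zeta$ and compatible with twisting. The Jordan-H\"older factors of a skyscraper sheaf pull back to sheaves of finite length, so it is stable. Rescaling $\zeta$ and the central charge gives the standard family.
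\end{proof}

Next we describe the degeneration of a divisor. Let $X\subset Y$ be the effective Cartier divisor of a section $q$ of $L$. Give $t$ and $\epsilon$ weight $1$, and give $\epsilon$ cohomological degree $-1$. The dg algebra
$$\cO_Y[t]\oplus L^{-1}[t]\epsilon,\qquad d\epsilon=tq,$$
resolves $\cO_Y[t]/(tq)$. Its reduction modulo $t$ is $\cO_Y\oplus L^{-1}\epsilon$ with zero differential. Let $\cT$ be the derived category of graded dg modules over this reduction with coherent total cohomology. We write $\langle1\rangle$ for raising the weights by one, and $\underline N\in D^b(Y)$ for the complex underlying $N\in\cT$.

Let $\cS$ be the analogous category for $\Bbbk[\epsilon]$, and let $T_j\in\cS$ be $\Bbbk$ placed in weight $-j$. The objects $S_j=T_j[-2j]$ satisfy $\operatorname{RHom}(S_j,S_l)=\Bbbk$ for $j\geq l$ and $0$ otherwise, and all compositions are nonzero. So finitely many consecutive $S_j$ generate the derived category of a quiver of type $A$.

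Twisting the weight $-j$ part by $L^j$ defines a functor $\otimes\colon D^b(Y)\times\cS\to\cT$. It satisfies $\underline{A\otimes T_j}=A\otimes L^j$ and
\begin{equation}\label{eq:kunneth}
\Hom^\bullet(A\otimes M,A'\otimes M')=\Hom^\bullet(A,A')\otimes\Hom^\bullet(M,M').
\end{equation}
Filtering by weight shows that the categories $D^b(Y)\otimes T_j$ form a semiorthogonal decomposition of $\cT$.

\section{Main Result}
\label{sec:main}

\begin{thm}\label{thm:main}
Let $X\subset P$ be a complete intersection of dimension $n\geq1$. Let $\omega$ and $B$ be $\bbR$-divisors on $P$ with $\omega$ ample, and define $Z_h$ by \eqref{eq:Zh}.
\begin{enumerate}
\item[(i)] The scheme $X$ has a standard family. The stability conditions $\sigma_{B+z\omega}$ extend to a family $\sigma_f$, $f\in\cU_n$, with central charges $Z_f$. Skyscraper sheaves are $\sigma_f$-stable of phase $1$.
\item[(ii)] If $E$ is $\sigma_f$-semistable, $\deg h\leq n$ and $|h|\leq|f|$ on $\bbR$, then $|Z_h(E)|\leq|Z_f(E)|$.
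\item[(iii)] Let $X$ be a smooth threefold and $\omega=\alpha H$ with $H$ integral and $\alpha>0$. Then every $\nu_{\omega,B}$-stable $E\in\cB^{\omega,B}$ with $\nu_{\omega,B}(E)=0$ satisfies \eqref{eq:bmt}.
\end{enumerate}
\end{thm}

Parts (i) and (ii) follow from Proposition \ref{prop:base}, Section \ref{sec:poly} and the next proposition. Part (iii) is deduced at the end.

\begin{prop}\label{prop:divisor}
Let $Y$ be a projective local complete intersection scheme of pure dimension $k\geq1$ with a standard family. Let $L=\sum d_aH_a$ with integers $d_a\geq0$. Then every effective Cartier divisor $i\colon X\to Y$ in $|L|$ has a standard family.
\end{prop}

We begin with stability conditions on $\cS$. For a polynomial $F(y)$ and $j\in\bbZ$ put
$$b_j(F)=\frac\pi2\int_\bbR\frac{F(j+it)}{\cosh^2\pi t}\,dt=\frac1{2\pi i}\int_{j-i\infty}^{j+i\infty}F\kappa,\qquad\kappa(\xi)=\frac{\pi^2}{\cos^2\pi\xi}.$$
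The residue theorem gives $b_{j+1}(F)-b_j(F)=F'(j+\frac12)$. Hence
\begin{equation}\label{eq:bernoulli}
b_j(F)=\Big(\frac{\partial/2}{\sinh(\partial/2)}F\Big)(j).
\end{equation}
On $\cS$ we use the lattice $\bbZ^{k+1}$, with $v(T_j)=(1,j,\dots,j^k)$.

\begin{lem}\label{lem:polygon}
There is a family $\tau_w$, $w\in\bbH$, on $\cS$ with central charge $T_j\mapsto b_j((y-w)^k)$. Up to shift, all but finitely many $\tau_w$-stable objects are among the $T_j$. If $\Im w$ is large, the stable objects are exactly the shifts of the $T_j$, and the phases of $T_j$ and $T_{j+1}$ differ by $O(1/\Im w)$.
\end{lem}
\begin{proof}
\emph{Step 1: a flat surface.} Put $F(\xi)=(\xi-w)^k$ and $U_j=b_j(F)$. Define $U\colon\bbH\to\bbC$ by
$$U(\xi)=\frac1{2\pi i}\Big(\int_\xi^{\xi+i\infty}F\kappa+\int_{\bar\xi-i\infty}^{\bar\xi}F\kappa\Big).$$
Since $|\partial U/\bar\partial U|=|F(\xi)/F(\bar\xi)|<1$, this is an orientation reversing local diffeomorphism. We give $\bbH$ the flat metric and the orientation pulled back from $\bbC$. For $x\in I_j=(j-\frac12,j+\frac12)$ we have
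\begin{equation}\label{eq:corner}
U(x+iy)=U_j-\frac y\pi F(x)\kappa(x)+O(y^3).
\end{equation}
Near the pole $p=j-\frac12$ use the coordinates $\rho=\Im(p-\xi)^{-1}$ and $\vartheta=\arg(\xi-p)$. Then
$$U=U_j-\frac1\pi\big(F(p)\rho+F'(p)\vartheta\big)+\frac{\sin^2\vartheta}{\rho}\cdot(\text{a smooth function of }\xi).$$
The ratio $F'(p)/F(p)$ is not real. So $U$ extends as a local diffeomorphism to the edges $\vartheta=0$ and $\vartheta=\pi$, and maps them to parallel rays starting at $U_j$ and $U_{j-1}$. The end $\rho\gg0$ is a half strip between these rays.

Cut off each such end along a straight line, and collapse each $I_j$ to a point called $j$. By the two expansions, $j$ is a corner whose angle is the variation of $\arg F$ on $I_j$. Each cut creates two more corners, whose angles add up to $\pi$.

\emph{Step 2: lines to infinity.} For $\lambda\neq0$ let $G$ be the coefficientwise imaginary part of $F/\lambda$. Its roots are real and simple, and
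$$\Im(U/\lambda)=\frac1\pi\Im\Psi,\qquad\Psi(\xi)=\int_\xi^{\xi+i\infty}G\kappa.$$
The bound $|G'/G|\leq k/\Im\xi$ gives $\Psi'/\Psi=2\pi i+O(1/\Im\xi)$, uniformly in $G$. So above a height $y_0=y_0(k)$, every branch of $\Im\Psi=0$ is nearly vertical and goes to $i\infty$. Along it $U$ tends to $0$.

Take $\lambda=U_j$ and put $\eta=1/(j-w)$. Then $F(j+t)/U_j=1+kt\eta+O(\eta^2)$ is a power series in $\eta$ with coefficients in $\bbR[t]$. Hence $G(j+t)/\Im\eta\to kt$ as $\eta\to0$. For the limit polynomial, $\Im\Psi/\Im\xi$ vanishes transversally along $[j,j+iy_0]$, and this persists for small $\eta$.

Thus, whenever $|j-w|$ exceeds a constant depending only on $k$, there is a straight path $\ell_j$ from the corner $j$ to a new point $*=i\infty$. It is mapped onto the segment from $U_j$ to $U(*)=0$. If two of these paths met before $*$, they would be the same level curve. So they are disjoint.

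For $N\gg0$, the part between $\ell_{-N}$ and $\ell_N$ is a closed disc $\Pi_N$ on which $U$ is continuous. Away from the corners $U$ is a local homeomorphism, and it maps edges to segments. By the argument principle its fibers are finite, so near $*$ the disc is also a sector. Therefore $\Pi_N$ is a flat polygon, and its shortest paths are unique. Whenever $\ell_j$ and $\ell_{j+1}$ exist, they bound a pentagon. The Gauss-Bonnet formula shows that its angle at $*$ is
\begin{equation}\label{eq:angle}
2\pi-O(1/|j-w|)>\pi.
\end{equation}

\emph{Step 3: the slicing.} Mark the corners $*,N,N-1,\dots,-N$. This is their counterclockwise order. Relabel them $0,\dots,m-1$ and extend the labels periodically. The indecomposable objects of $\langle S_N,\dots,S_{-N}\rangle$ can be written $M_{ab}$ with $a<b<a+m$, where $M_{0b}=S_{N+1-b}$ and $M_{b,a+m}=M_{ab}[1]$. There are triangles $M_{ab}\to M_{ac}\to M_{bc}$ for $a<b<c<a+m$, and
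$$\Hom(M_{ab},M_{cd})\neq0\iff a\leq c<b\leq d<a+m.$$
The central charge of $M_{ab}$ is $U(b)-U(a)$.

Call a straight path between marked corners a \emph{segment} if it contains no other marked corner. Lift the direction of $\partial\Pi_N$ to a real function on the universal cover, jumping by the exterior angle at each corner. Suppose $a$ and $b$ are joined by a segment. Let $\pi\phi_{ab}$ be the direction of the edge leaving $a$ plus the angle from this edge to the segment.

The Gauss-Bonnet formula for subpolygons gives $\phi_{b,a+m}=\phi_{ab}+1$. It also shows that if $M_{ab}$ and $M_{cd}$ belong to segments and $\Hom(M_{ab},M_{cd})\neq0$, then the segments meet, at the angle $\pi(\phi_{cd}-\phi_{ab})\geq0$. Let $\cP(\phi)$ be the extension closure of the objects of segments with phase $\phi$. We have just seen that these categories satisfy the required vanishing of morphisms.

The unmarked corners are convex. So the shortest path between any two marked corners $a,b$ is a chain of segments, meeting at angles at least $\pi$. By the triangles above, $M_{ab}$ has a filtration with one factor for each of these segments. Suppose that a factor $M'$ is followed by a factor $M''$ of larger phase. If $\Hom(M'',M'[1])\neq0$, the two segments would meet at an angle less than $\pi$. So we can exchange these factors. Repeating this gives the HN filtration.

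Normalize the phases so that $\phi(T_N)$ is close to $0$. By \eqref{eq:angle} this is consistent as $N$ grows. Also by \eqref{eq:angle}, every shortest path from the corner $\pm(N+1)$ to another marked corner of $\Pi_{N+1}$ passes through $*$. Hence the only new segments of $\Pi_{N+1}$ are $\ell_{\pm(N+1)}$, and we obtain a slicing of $\cS$. The support property holds because $|U_j|\sim|j|^k$. For large $\Im w$ all $\ell_j$ exist, and the last assertion follows from \eqref{eq:angle}.

\emph{Step 4: continuity.} A segment is a regular level curve of some $\Im\Psi$. It ends at $*$ or, by \eqref{eq:corner}, at a simple root of $G$ inside some $I_j$. It therefore persists when $w$ varies, provided $\lambda$ varies so that both ends stay on the same level. Its phase varies continuously. For the $\ell_j$ with $|j|$ large this is uniform in $j$. So $d(\tau_w,\tau_{w'})\to0$ as $w'\to w$.
\end{proof}

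The phases of $\tau_w$ accumulate only at integers. Call $\theta\in(0,1)$ \emph{regular} if it is not a phase of $\tau_w$, and put $\cB_\theta=\cP_{\tau_w}(\theta,\theta+1]$.

\begin{lem}\label{lem:product}
For $\sigma=(Z,\cP)\in\Stab_\Lambda(D^b(Y))$ and $w\in\bbH$ there is a stability condition $\sigma\boxtimes\tau_w$ on $\cT$, with lattice $\Lambda\otimes\bbZ^{k+1}$ and central charge $Z\otimes Z_{\tau_w}$. It depends continuously on $(\sigma,w)$. For every regular $\theta$, it is the only stability condition with this central charge such that
\begin{equation}\label{eq:char}
\text{all phases of $\cP(\phi)\otimes\cB_\theta$ lie in $[\phi+\theta,\phi+\theta+1]$, for all $\phi$.}
\end{equation}
\end{lem}
\begin{proof}
Fix a regular $\theta$, and let $[\alpha,\beta]\subset(\theta,\theta+1)$ be the convex hull of the phases in $\cB_\theta$. This heart has finite length. Let $M_l$ be its simple objects and $\lambda_l$ their central charges, and put $r_l=\lceil|\lambda_l|\rceil$. Let $\cG_\theta(\phi)$ be the extension closure of all $\cP(\phi)\otimes M_l$.

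We claim that $\cG_\theta$ is a slicing. The vanishing of morphisms follows from \eqref{eq:kunneth}. Every object has a filtration with factors $A\otimes M_l$, where $A$ is semistable. Choose one for which $\sum r_l\,m(A)$ is minimal. Suppose that $A'\otimes M_{l'}$ is followed by $A\otimes M_l$ with $\phi(A')<\phi(A)$. By \eqref{eq:kunneth} their extension splits, unless $l=l'$ and it comes from a nonsplit extension in $D^b(Y)$. The latter is excluded by Lemma \ref{lem:mass} and minimality. So the factors can be sorted by phase.

Enlarge the lattice to $\Lambda\otimes\bbZ^{k+2}$ by assigning $(v(M_l),r_l)$ to $M_l$. Then $\cG_\theta$, with the central charge $A\otimes M_l\mapsto r_lZ(A)$, satisfies the support property. The numbers $\lambda_l/r_l$ lie in a compact subset of the sector with phases $[\alpha,\beta]$. Lemma \ref{lem:sector} yields a stability condition $(Z\otimes Z_{\tau_w},\cP_\theta)$ with
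$$\cG_\theta(\phi)\subset\cP_\theta[\phi+\alpha,\phi+\beta].$$
The extra coordinate of the lattice can now be dropped. Two stability conditions satisfying \eqref{eq:char} are at distance at most $1$. So uniqueness follows from Lemma \ref{lem:unique}.

Let $\theta'>\theta$ be regular, with $\alpha$ the only phase in between. A simple object of $\cB_{\theta'}$ lies in $\cB_\theta$ or equals $M[1]$ with $M$ of phase $\alpha$. In the second case let $A\in\cP(\phi)$. The central charge of $A\otimes M$ has phase $\phi+\alpha$, which is the lower bound for its phases in $\cP_\theta$. So $A\otimes M$ is semistable for $\cP_\theta$. It follows that $\cG_{\theta'}(\phi)\subset\cP_\theta[\phi+\alpha,\phi+\alpha+1]$. The same inclusion holds for $\cP_{\theta'}$, and Lemma \ref{lem:unique} gives $\cP_\theta=\cP_{\theta'}$. Thus the result does not depend on $\theta$.

Finally, $\cB_\theta$ is locally constant in $w$ and $[\alpha,\beta]\subset(\theta,\theta+1)$. So the small deformations given by (F1) still satisfy \eqref{eq:char}. This proves continuity.
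\end{proof}

For $\zeta\in\bbH^r$, let $\sigma_{\zeta,f}$ be the polarization of the degree $k$ family $z\mapsto\sigma_{\zeta+zL}$. By uniqueness, $\sigma_{\zeta,f}\otimes L=\sigma_{\zeta,f(x-1)}$. Put $f_u(x)=b_0((x+y-2u)^k)$. By \eqref{eq:bernoulli},
\begin{equation}\label{eq:todd}
Z_{\zeta,f_u}=-\int e^{-\zeta-(2u+\frac12)L}\frac{L}{1-e^{-L}}\ch.
\end{equation}
The next lemma merges the parameters of the two factors.

\begin{lem}\label{lem:contract}
There is a family $\hat\sigma_{\zeta,u}$ on $\cT$, for $(\zeta,u)\in\bbH^r\times\bbH$, with class map $N\mapsto v(\underline N)$ and central charge $Z_{\zeta,f_u}(\underline N)$. It is invariant under $\langle1\rangle$.

There is $R=R(k)$ such that the following holds for $\Im u\geq R$. We have $f_u\in\cU_k$. The semistable objects of phase $\phi$ are the direct sums of objects $N$ of a single weight with $\underline N\in\cP_{\zeta,f_u}(\phi)$.
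\end{lem}
\begin{proof}
\emph{Step 1: approximations.} For $\Phi(x,y)$ of bidegree at most $(k,k)$, consider the central charge
$$A\otimes T_j\mapsto Z_{\zeta,b_j(\Phi)}(A),$$
where $b_j$ acts on $y$. For $\Phi=(x-z)^k(y-w)^k$ it belongs to $\sigma_{\zeta+zL}\boxtimes\tau_w$.

Polarize in $z$ and then in $w$. This gives a family for $\Phi=\prod_a(x-z_a)(y-w_a)$. Set $z_a=w_a=u_a$, and polarize in each $u_a$ in turn, with degree $2$. Each factor becomes $\frac12((x-u_a)(y-u_a')+(x-u_a')(y-u_a))$. Now set $u_a=u$ and $u_a'=i/s$ with $s>0$, and rescale. We obtain a family $\hat\sigma_{\zeta,u,s}$ for $\Phi=\varphi^k$, where
$$\varphi(x,y)=(x-u)(1+isy)+(y-u)(1+isx).$$
For $u=i/s$ it is a rescaled product. At $s=0$ the central charge is the one in the lemma.

\emph{Step 2: large volume.} Let $\Im u\geq R$ and $0\leq s\leq1/R$. Then $\varphi$ has no zero with $\Im x<R$ and $\Im y<R$. Indeed, $(x-u)/(1+isx)$ maps the half plane $\Im x<R$ into a convex set not containing $0$. It follows that, for real $x$ and complex $t$,
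$$|\varphi(x,j+t)/\varphi(x,j)-1|\leq|t|/R.$$
So the quotients of $b_j(\varphi^k)$ and of $b_{j+1}(\varphi^k)$ by $\varphi(x,j)^k$ are $1+O(1/R)$ on $\bbR$. Moreover, $\varphi(x,j)=a_j(x-z_j)$ with $\Im z_j\geq R$ and $a_j=1-isu+2isj$. In particular $\Re a_j\geq1$.

For large $R$, the polynomial $b_j(\varphi^k)$ is thus a multiple of an element of $\cU_k$. Let $\sigma^{(j)}$ be the corresponding rescaled member of $\sigma_{\zeta,f}$, where the argument of the scalar is taken close to $k\operatorname{Arg}a_j$. Proposition \ref{prop:measure}, applied along line segments, gives $d(\sigma^{(j)},\sigma^{(j+1)})\leq\frac12$. It also compares $\sigma^{(j)}$ with $\sigma_{\zeta+z_jL}$. By \eqref{eq:gap}, the masses for $\sigma^{(j)}$ therefore have a positive lower bound independent of $j$ and $s$.

Let $A\in\cP^{(j)}(\phi)$ and $A'\in\cP^{(l)}(\phi')$. By \eqref{eq:kunneth},
\begin{equation}\label{eq:far}
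\Hom(A\otimes T_j,A'\otimes T_l[e])\neq0\ \Longrightarrow\ j\geq l\ \text{ and }\ \phi\leq\phi'+e-\tfrac32(j-l).
\end{equation}
Filter an object by weight, refine by the HN filtrations for the $\sigma^{(j)}$, and sort the factors using \eqref{eq:far}. This shows that the direct sums of objects in the $\cP^{(j)}(\phi)\otimes T_j$ form a slicing.

For $s>0$, the $z_j$ stay in a compact set and $|a_j|$ grows like $|j|$. So this slicing has the support property for $\Lambda\otimes\bbZ^{k+1}$ and varies continuously. At $u=i/s=iR$ it agrees with the rescaled product up to an even shift, by Lemma \ref{lem:polygon} and \eqref{eq:char}. We absorb this shift. By (F1), the slicing is then that of $\hat\sigma_{\zeta,u,s}$ whenever $\Im u\geq R$ and $0<s\leq1/R$.

\emph{Step 3: the limit $s\to0$.} By Lemma \ref{lem:deriv}, the phases and logarithmic masses of $\hat\sigma_{\zeta,u,s}$ are locally Lipschitz in $(\zeta,u)$, uniformly in $s$. Fix $(\zeta,u)$ and $M\in\cT$. The constants below do not depend on $s\in(0,1/R]$.

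The phases and the mass of $M$ for $\hat\sigma_{\zeta,iR,s}$ are bounded, since each $\sigma^{(j)}$ extends continuously to $s=0$. Hence the $\hat\sigma_{\zeta,u,s}$-stable factors of $M$ have bounded phases and bounded total mass when measured with $\hat\sigma_{\zeta,iR,s}$. By the lower bound on masses, the number of weights occurring in them is bounded.

Suppose that this set of weights has a long gap. By \eqref{eq:far} there are no extensions across the gap. So each stable factor lies on one side, and $M$ splits accordingly. Both summands are nonzero, because each has a nontrivial filtration by stable objects of nonincreasing phase. Thus every long gap lies between two weights of $M$. The weights are therefore bounded. The support property of finitely many $\sigma^{(j)}$ now shows that the stable factors have only finitely many classes.

By Lemma \ref{lem:analytic}, one filtration of $M$ has stable factors of nonincreasing phase for all small $s$. Their masses are bounded below, so their central charges do not vanish at $s=0$ and their phases converge. Hence the categories
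$$\hat\cP_{\zeta,u}(\phi)=\{N:\phi^\pm_{\zeta,u,s}(N)\to\phi\text{ as }s\to0\}$$
form a slicing compatible with the limiting central charge.

The Lipschitz bounds and the inequalities of Lemma \ref{lem:deriv} pass to the limit. By \eqref{eq:todd}, the derivatives of the central charge in $\zeta$ determine $v(\underline N)$. This proves the support property and continuity. For $\Im u\geq R$ the limit is the slicing of Step 2 at $s=0$. There $b_j(\varphi^k)=f_u(x+j)$, which gives the stated description. That description is invariant under $\langle1\rangle$, so the whole family is invariant by (F1).
\end{proof}

We can now return from the degenerate divisor to $X$.

\begin{proof}[Proof of Proposition \ref{prop:divisor}]
Let $\mathcal R$ be the bounded derived category of graded coherent $\cO_Y[t]/(tq)$-modules. Inverting $t$ gives an essentially surjective functor $\rho\colon\mathcal R\to D^b(X)$. Reduction modulo $t$ gives $j^*\colon\mathcal R\to\cT$, with right adjoint $j_*$. Base change from $\{0\}\subset\mathbb A^1$ yields triangles
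$$\cF\langle1\rangle\xrightarrow{t}\cF\to j_*j^*\cF,\qquad N\langle1\rangle[1]\to j^*j_*N\to N.$$
The complex $i_*\rho\cF$ is the part of $\cF$ of any large weight. So it is an iterated extension of the weight components of $j^*\cF$.

Fix $\hat\sigma=\hat\sigma_{\zeta,u}$, and define
$$\cP(\phi)=\{\rho\cF:j^*\cF\in\hat\cP(\phi)\}.$$
By \eqref{eq:grr} and \eqref{eq:todd}, the central charge of $j^*\cF$ is $Z_{\zeta'}(\rho\cF)$, where $\zeta'=\zeta+(2u+\frac12)L$. The support property is inherited in the same way.

The graded $\Bbbk[t]$-module $\bigoplus_l\Hom(\cF\langle l\rangle,\cG)$ is finitely generated. Inverting $t$ in it computes $\Hom(\rho\cF,\rho\cG)$. Modulo $t$ it embeds into $\bigoplus_l\Hom(j^*\cF\langle l\rangle,j^*\cG)$. As $\hat\sigma$ is invariant under $\langle1\rangle$, Nakayama's lemma gives
\begin{equation}\label{eq:nakayama}
\phi^-(j^*\cF)>\phi^+(j^*\cG)\ \Longrightarrow\ \Hom(\rho\cF,\rho\cG)=0.
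\end{equation}

It remains to find HN filtrations. Given $E\neq0$, choose $\cF$ with $\rho\cF\cong E$ and $m(j^*\cF)$ minimal. We use induction on this mass. Let $A\to j^*\cF\to N$ be the triangle in which $A$ is the first HN factor. We may assume $N\neq0$.

Let $\cF^1$ be the fiber of $\cF\to j_*N$. Then $\rho\cF^1\cong E$, and the octahedral axiom gives a triangle $N\langle1\rangle\to j^*\cF^1\to A$. It splits by Lemma \ref{lem:mass} and minimality. In particular $\cF^1$ is again minimal. Repeating this, we obtain a tower with triangles
$$\cF^{l+1}\to\cF^l\to j_*N\langle l\rangle,\qquad j^*\cF^l\cong A\oplus N\langle l\rangle,$$
where the maps $j^*\cF^{l+1}\to j^*\cF^l$ factor through the projection to $A$.

The tower is eventually constant in each weight. Its homotopy limit $\cF^\infty$, taken in graded quasi-coherent modules, is computed weight by weight and satisfies $j^*\cF^\infty\cong A$. In each weight it is bounded and coherent, it vanishes in very negative weights, and $t$ is an isomorphism in large weights. So $\cF^\infty\in\mathcal R$. The cone $\cG$ of $\cF^\infty\to\cF$ has $j^*\cG\cong N$. By induction, $\rho\cG$ has an HN filtration. Its phases are less than $\phi(A)$ by \eqref{eq:nakayama}. Together with $\rho\cF^\infty$ this is the HN filtration of $E$.

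By \eqref{eq:nakayama}, passing from $\hat\sigma$ to $\cP$ does not increase distances, so we get a family over $\bbH^r\times\bbH$. The map $(\zeta,u)\mapsto\zeta'$ onto $\bbH^r$ is open with convex fibers. By (F1) the family descends to a family $\sigma^X_{\zeta'}$ over $\bbH^r$.

Let $\Im u\geq R$. If $\cF=E\otimes\Bbbk[t]$, then $j^*\cF$ is $i_*E$ placed in weight $0$. With the description in Lemma \ref{lem:contract}, this gives one direction of
\begin{equation}\label{eq:restrict}
E\in\cP^X_{\zeta'}(\phi)\iff i_*E\in\cP_{\zeta,f_u}(\phi).
\end{equation}
The other direction holds because $i_*\rho\cF$ is an extension of the weight components of $j^*\cF$.

In this range the family on $X$ is therefore compatible with twisting. Its skyscraper sheaves are stable of phase $1$, by Lemma \ref{lem:point} on $Y$. The first property extends to all $\zeta'$ by (F1). The second extends by Lemma \ref{lem:point} in the variable $u$.
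\end{proof}

The last step is the comparison with tilt-stability.

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
We use the family $\sigma_f$ attached to $(H,B)$. Write $\mu=\mu_{H,B}$, $\ch^b=\ch^{B+bH}$ and $\cB^b=\cB^{H,B+bH}$.

On a smooth variety of dimension $n\geq2$, assume that the skyscraper sheaves $k(x)$ are stable of phase $1$. Any other stable $E\in\cP(0,1]$ has $\Hom(E,k(x)[e])=0$ for $e<0$ and $e\geq n$. So objects of $\cP(0,1]$ have cohomology in degrees $[1-n,0]$, and $\cH^{1-n}$ is torsion free (compare \cite[Lemma 10.1]{Bri08}).

In particular, let $S\in|lH|$ be a smooth surface with its standard family. The heart of $\sigma^S_{B+(b+ia)H}$ is a tilt of $\operatorname{Coh}(S)$. Torsion free quotients of sheaves in its torsion class have slope at least $b$. Subsheaves of sheaves in its torsion free class have slope at most $b$.

\emph{Step 1: the Bogomolov inequality.} Let $F$ be a torsion free slope semistable sheaf on $X$, of slope $\mu$. By \cite{MR82}, its restriction to a suitable $S$ is semistable. Then $F|_S$ lies in the heart for $b<\mu$, and $F|_S[1]$ does for $b>\mu$. By continuity $F|_S$ has phase $0$ for $b=\mu$. Letting $a\to0$ gives $H\ch_2^\mu(F)\leq0$. Equivalently, for all $b$,
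\begin{equation}\label{eq:bog}
H\ch_2^b(F)\leq\tfrac12(\mu-b)^2H^3\ch_0(F).
\end{equation}

\emph{Step 2: the hearts.} For $t=(t_1,t_2)$ with $t_1<t_2$, put $g=(x-t_1)(x-t_2)$. By the Hermite-Biehler theorem, the $f\in\cU_3$ with $\Im f$ proportional to $g$ are
$$f=g\cdot\Big(x-c_0-\frac{c_1}{x-t_1}-\frac{c_2}{x-t_2}\Big),\qquad c_0\in\bbH,\quad c_1,c_2>0.$$
They form a connected set, so they all have the same heart $\cA_t=\cP_f(0,1]$. For fixed $c_0,c_1,c_2$ we have $\Im(\partial_{t_l}f/f)\leq0$ on $\bbR$. By Proposition \ref{prop:measure}, phases decrease when $t_1$ or $t_2$ increases. With $b=(t_1+t_2)/2$ and $\delta=(t_2-t_1)/2$, the function $\Im Z_f$ is a positive multiple of
$$\Theta=H\ch_2^b-\tfrac12\delta^2H^3\ch_0.$$

We claim that every $E\in\cA_t$ satisfies
\begin{equation}\label{eq:slopes}
\mu_{\min}(\cH^0(E))\geq t_2,\qquad\mu_{\max}(\cH^{-2}(E))\leq t_1.
\end{equation}
Lowering $t_1$ to $t_1'$ raises phases, so the top $\cA_{(t_1',t_2)}$-cohomology of $E$ is in degree at most $0$. The cohomology object in degree $0$ has the same $\cH^0$ as $E$. Dually, raising $t_2$ does not affect $\cH^{-2}$. So it suffices to prove \eqref{eq:slopes} for large $\delta$.

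Let $i\colon S\to X$ be a general member of $|H|$. For large $a$ and $z=b+ia$, statement \eqref{eq:restrict} says that $i_*$ preserves semistability and phases from $\sigma^S_{B+(z+\frac12)H}$ to $\sigma_f$. Here $f=(x-z)^3-\frac14(x-z)$. This $f$ has $\delta^2=a^2/3+1/12$, so all large $\delta$ occur. By adjunction,
$$i^*E\in\cP^S(>0),\qquad i^*E(H)[-1]\in\cP^S(\leq1).$$
Therefore $\mu_{\min}(\cH^0(E))\geq b+\frac12$ and $\mu_{\max}(\cH^{-2}(E))\leq b-\frac12$.

It follows that $\cA_t\subset\langle\cB^b,\cB^b[1]\rangle$. So $\cA_t$ is the tilt of $\cB^b$ at a torsion pair $(\cT',\cF')$, with $\Theta\geq0$ on $\cT'$ and $\Theta\leq0$ on $\cF'$. If $\cH^0(E)$ has positive rank, its last slope HN factor is a quotient in $\cB^b$ of an object of $\cT'$. Hence it has $\Theta\geq0$, and \eqref{eq:bog} shows that its slope is at least $b+\delta=t_2$. If $G$ is the first slope HN factor of $\cH^{-2}(E)$, then $G[1]$ is a subobject of an object of $\cF'$. In the same way $\mu(G)\leq t_1$. This proves \eqref{eq:slopes}.

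\emph{Step 3: the inequality.} Take $t=(-\alpha,\alpha)$ and $f=(x-i)g-2x$. By \eqref{eq:slopes}, $\cA_t$ is a tilt of $\cB^0=\cB^{\omega,B}$ at a torsion pair $(\cT',\cF')$. Moreover, $\Theta$ is a positive multiple of the numerator of $\nu_{\omega,B}$.

By \eqref{eq:bog}, an object of $\cB^0$ with $H^2\ch_1^B=0$ and $\Theta\leq0$ is a sheaf of finite length, and so lies in $\cT'$. Thus $\nu_{\omega,B}\geq0$ on $\cT'$ and $\nu_{\omega,B}\leq0$ on the nonzero objects of $\cF'$. A $\nu_{\omega,B}$-stable object $E$ must therefore lie in $\cT'$ or in $\cF'$. If $\nu_{\omega,B}(E)=0$, then $Z_f(E)$ is real, and so $E$ is $\sigma_f$-semistable.

Let $\lambda$ be the measure of Proposition \ref{prop:measure}. Taking $h=\bar f$ gives $\int\bar f/f\,d\lambda=1$, so $\lambda$ is supported on $\{-\alpha,\alpha,\infty\}$. Taking $h=x$ gives
$$-\tfrac16H^2\ch_1^B(E)=-\tfrac12Z_f(E)\,\lambda(\{\pm\alpha\}).$$
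Since $H^2\ch_1^B(E)>0$, this shows $Z_f(E)>0$. Finally, $h=xg$ gives
$$\frac{\alpha^2}6H^2\ch_1^B(E)-\ch_3^B(E)=Z_f(E)\,\lambda(\{\infty\})\geq0,$$
which is \eqref{eq:bmt}.
\end{proof}

\end{document}
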